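\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\eps}{\varepsilon}

\title{Polytopes without Rupert's property in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A convex body is Rupert if a congruent copy of it can pass through a straight hole in its interior. In this work, we show that polytopes without this property exist in every dimension $d\ge3$, and that they are typical among polytopes with many vertices on a sphere. The convex hull of $N$ uniform random points on the sphere is Rupert with probability $\exp(-\Theta(N^{(d-2)/(d-1)}))$. We obtain the corresponding sharp exponent for shadows of each dimension from $2$ to $d-1$. We also show that every body of constant width is a limit of non-Rupert polytopes that stay non-Rupert when their vertices are perturbed. To exclude all passages, we compare directional widths by means of support pairs. An analytic estimate treats nearly coinciding shadows, and a finite covering reduces the problem to polynomially many tests. The proof uses no computer.
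\end{abstract}

\section{Introduction}
This section states Rupert's problem, recalls what is known and where that knowledge stops, and then describes our results.

A \emph{$k$-frame} is a linear isometry $p:\R^k\to\R^d$. The corresponding \emph{shadow} of a convex body $K\subset\R^d$ is $p\T K\subset\R^k$. The translates of these sets are exactly the congruent copies of the orthogonal projections of $K$ to $k$-dimensional subspaces. We call $K$ \emph{$k$-Rupert} if
\begin{equation}\label{eq:rupert}
 p\T K+t\subset\inte(q\T K)
\end{equation}
for some $k$-frames $p,q$ and some $t\in\R^k$. The body is \emph{Rupert} if it is $(d-1)$-Rupert. In that case a straight hole with cross-section $p\T K+t$ can be drilled through $K$, and a copy of $K$ slides through it. Every polygon is Rupert, since its width is not constant, so the problem begins in dimension three.

The name comes from the seventeenth-century observation that the cube has this property, see~\cite{Schrek}. Scriba~\cite{Scriba} treated the tetrahedron and the octahedron. Jerrard, Wetzel and Yuan~\cite{JWY} completed the Platonic solids and suggested that every convex polyhedron in $\R^3$ might be Rupert. Most Archimedean solids were then shown to be Rupert, geometrically~\cite{CYZ} and by numerical search~\cite{SYalg}. In higher dimensions, Huber, Shultz and Wetzel~\cite{HSW} proved that all cubes are Rupert.

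Steininger and Yurkevich~\cite{SY} disproved the three-dimensional conjecture with a polyhedron that has $90$ vertices. They subdivide a five-dimensional space of orientations into millions of regions. A computer excludes each region by one of two criteria, a global one and a local one for nearly congruent shadows. This leaves open whether such polytopes exist in every dimension, and whether they are exceptional or common. We know of no earlier example for $d\ge4$, and of no earlier proof for $d=3$ that avoids computation.

Our method has a parallel in a different fitting problem. Bartels, Choy, Wu and Li~\cite[Section~5]{BCWL} prove that a certain space curve fits into no slab of width less than one. A fixed pair of points of the curve bounds the directional width from below, and by linearity it does so on a whole cone of directions. They treat the critical directions, where equality holds, analytically, and cover the other directions by finitely many cones with one support pair each. We also use support pairs, in a similar scheme with pairs of frames in place of directions. The separation into a local and a global case has its counterpart in~\cite{SY}. Combining random points with a finite net of motions is a standard device, recently applied to universal covers in~\cite{ABPR}.

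\paragraph{Our contribution.}
The critical pairs of frames are those with $p=\pm q$. We show that a pair close to them can be replaced by a pair of linear maps at a fixed distance, and that a support pair for the replacement also excludes the original pair. One finite covering then handles all pairs of frames. For random vertices, each cell of the covering has many independent chances to contain a support pair. Section~\ref{sec:search} explains the choice of candidates, Section~\ref{sec:construction} constructs them, Section~\ref{sec:width} gives the width comparison, and Section~\ref{sec:parameters} estimates the probabilities.

Our main result is Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:main}
Let $d\ge3$, and let $P_N$ be the convex hull of $N$ independent uniform points on the unit sphere of $\R^d$. There are positive constants $c,C,N_0$, depending only on $d$, such that for $2\le k\le d-1$ and $N\ge N_0$,
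\begin{equation}\label{eq:main}
 \exp\bigl(-CN^{\frac{k-1}{d-1}}\bigr)
 \le\Pr(P_N\text{ is $k$-Rupert})
 \le\exp\bigl(-cN^{\frac{k-1}{d-1}}\bigr).
\end{equation}
Moreover, if $N\ge10^{18(d-1)}$, then $P_N$ fails to be Rupert with probability at least $1/2$. Consequently there are non-Rupert polytopes in every dimension $d\ge3$.
\end{theorem}

The sphere can be replaced by other bodies, and the examples are stable.

\begin{theorem}\label{thm:dense}
Let $d\ge3$. Every body of constant width in $\R^d$ is a Hausdorff limit of polytopes $P$ with the following property. For each $2\le k\le d-1$, no $k$-dimensional shadow of $P$ is properly contained in a congruent copy of another one. In particular, $P$ is not $k$-Rupert. The property persists under all sufficiently small displacements of the vertices of $P$.
\end{theorem}

Thus the examples can be taken simplicial and with rational vertices.

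\section{Heuristic search for candidate polytopes}\label{sec:search}
We briefly describe the count that suggests the construction. No later argument depends on it.

All $k$-dimensional shadows of a ball are congruent. For a polytope inscribed in a ball, a comparison of two shadows is therefore decided by the small errors of approximation. With $N$ vertices, these errors fluctuate on the angular scale $s\approx N^{-1/(d-1)}$. The boundary of a shadow then consists of about $s^{1-k}$ roughly independent pieces, and~\eqref{eq:rupert} requires a favorable outcome on every piece. This should have probability exponentially small in $s^{1-k}$. At this resolution there are only polynomially many pairs of frames, so for $k\ge2$ none should succeed.

The count misses the pairs of frames that are much closer than $s$. Their shadows are strongly dependent, and the margin by which one protrudes from the other tends to zero. These pairs need a separate estimate.

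\section{Exact construction and directional widths}\label{sec:construction}
Table~\ref{tab:notation} collects the notation. Norms of linear maps are operator norms.

\begin{table}[ht]
\centering
\caption{Notation for the polytopes and their certificate}\label{tab:notation}
\small
\begin{tabular}{@{}ll@{}}
\toprule
Notation & Meaning\\
\midrule
$B,\ S,\ \sigma$ & Unit ball of $\R^d$, unit sphere, uniform probability measure on $S$.\\
$U(x,\rho)$ & The set $\{\xi\in S:|\xi-x|\le\rho\}$, for $x\in\R^d$.\\
$U^\pm(x,\rho)$ & The union $U(x,\rho)\cup U(-x,\rho)$.\\
$y(\xi),\ v(\xi)$ & Support point with normal $\xi$, and its perturbation.\\
$X,\ P$ & Finite set of normals, and the resulting polytope.\\
$W_K(n)$ & Directional width of $K$.\\
$p,q,\ r$ & Two $k$-frames, and a linear map extrapolated from them.\\
$s,\ \eps,\ M$ & Angular scale, and the two constants in~\eqref{eq:constants}.\\
\bottomrule
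\end{tabular}
\end{table}

\subsection{Widths of shadows}
For $n\in\R^d$ put
\[
 W_K(n)=\max_{x,x'\in K}\ip n{x-x'}.
\]
The width of $p\T K+t$ in a unit direction $\theta\in\R^k$ is $W_K(p\theta)$, whatever $t$ is. We say that $K$ has \emph{incomparable $k$-shadows} if for all $k$-frames $p\ne\pm q$ there is a unit vector $\theta$ with
\begin{equation}\label{eq:incomparable}
 W_K(p\theta)>W_K(q\theta).
\end{equation}

\begin{lemma}\label{lem:shadows}
If $K$ has incomparable $k$-shadows, then $p\T K+t\subset q\T K$ holds only with equality, and $K$ is not $k$-Rupert. If $K$ has incomparable $2$-shadows, then it has incomparable $k$-shadows for every $k\ge2$.
\end{lemma}
\begin{proof}
The inclusion gives $W_K(p\theta)\le W_K(q\theta)$ for all $\theta$, so $p=\pm q$. The two shadows then have the same width in every direction. Their support functions are ordered and have equal even parts, hence they coincide.

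For the second assertion, let $p\ne\pm q$ be $k$-frames. The kernels of $p-q$ and $p+q$ are proper subspaces of $\R^k$, so some vector lies in neither. Restrict $p$ and $q$ to a plane containing that vector and apply the hypothesis.
\end{proof}

\subsection{The polytopes}
Let $K_1$ be a body of constant width $2$, let $0<a\le1$, and set
\[
 K_0=(1-a)K_1+aB.
\]
For $a=1$ this is the unit ball. Since $K_0-K_0=2B$, the support sets of $K_0$ in the directions $\xi$ and $-\xi$ have difference $\{2\xi\}$. Each unit vector $\xi$ therefore has a unique support point $y(\xi)$, and
\begin{equation}\label{eq:opposite}
 y(\xi)-y(-\xi)=2\xi.
\end{equation}
The same applies to $K_1$, with support points $y_1(\xi)$, and $y(\xi)=(1-a)y_1(\xi)+a\xi$.

Fix the parameters
\begin{equation}\label{eq:constants}
 \eps=\frac{\sqrt a}{20},\qquad M=\frac7{\sqrt a},\qquad 0<s\le\frac a{1000}.
\end{equation}
They satisfy $2s^2\le\eps s/2$ and $Ms\le0.007$. For a finite set $X\subset S$ we consider all polytopes
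\begin{equation}\label{eq:polytope}
 \boxed{\quad P=\conv\{v(\xi):\xi\in X\},\qquad
 |v(\xi)-y(\xi)|\le\frac{as^2}{100}.\quad}
\end{equation}
The set $X$ and the scale $s$ are selected in Section~\ref{sec:parameters}.

\begin{proposition}\label{prop:deficit}
For $n,\xi\in S$ let $D(n,\xi)=\ip n{y(n)-y(\xi)}$. Then
\begin{equation}\label{eq:deficit}
 \tfrac a2|n-\xi|^2\le D(n,\xi)\le|n-\xi|^2,
\end{equation}
and for $\xi,\xi'\in X$,
\begin{equation}\label{eq:pair}
 \Bigl|\ip n{v(\xi)-v(\xi')}-\bigl(2-D(n,\xi)-D(-n,\xi')\bigr)\Bigr|\le0.02\,as^2.
\end{equation}
\end{proposition}
\begin{proof}
The lower bound follows from $\ip n{y_1(n)-y_1(\xi)}\ge0$ and $\ip n{n-\xi}=\frac12|n-\xi|^2$. By~\eqref{eq:opposite},
\[
 D(n,\xi)+D(-n,-\xi)=2\ip n{n-\xi}=|n-\xi|^2.
\]
Both summands are nonnegative, which gives the upper bound. Equation~\eqref{eq:opposite} also gives
\[
 \ip n{y(\xi)-y(\xi')}=2-D(n,\xi)-D(-n,\xi'),
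\]
and~\eqref{eq:pair} follows from~\eqref{eq:polytope}.
\end{proof}

\section{Width comparison for every pair of shadows}\label{sec:width}
This section is deterministic. Before giving the estimates, we outline how they fit together.

By Proposition~\ref{prop:deficit}, $P$ is narrow in a direction $n$ if $X$ stays away from $\pm n$. It is wide in a direction $z$ if $X$ has points very close to both $z$ and $-z$. If the two frames are far apart, we look for this pattern with $n=q\theta$ and $z=p\theta$.

If they are close, $p\theta$ and $q\theta$ cannot be distinguished at the scale $s$. We then continue from $q\theta$ through $p\theta$ to a direction $z$ at distance about $s$. We arrange that the pair of vertices realizing the width at $q\theta$ has a larger separation at $z$. The separation of a fixed pair is linear in the direction, so it is also larger at the intermediate direction $p\theta$, however close that is to $q\theta$. This parallels the cone argument of~\cite[Section~5.3]{BCWL}, here in a comparison of two widths.

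\subsection{Moving away from the critical pairs}
Fix $k\ge2$. A pair $(q,r)$ is \emph{admissible} if $q$ is a $k$-frame and $r:\R^k\to\R^d$ is a linear map with
\begin{equation}\label{eq:admissible}
 1\le|r\theta|\le1+2s^2\quad(|\theta|=1),\qquad
 \norm{r-q}\ge2s,\qquad\norm{r+q}\ge2s.
\end{equation}

\begin{lemma}\label{lem:extend}
Let $p,q$ be $k$-frames with $0<\norm{p-q}\le\norm{p+q}$. Put
\begin{equation}\label{eq:extend}
 \lambda=\max\Bigl\{1,\frac{2s}{\norm{p-q}}\Bigr\},\qquad r=q+\lambda(p-q).
\end{equation}
Then $(q,r)$ is admissible.
\end{lemma}
\begin{proof}
If $\lambda=1$, then $r=p$ and $\norm{p+q}\ge\norm{p-q}\ge2s$. If $\lambda>1$, then $\norm{r-q}=2s$ and $\norm{r+q}\ge2-2s\ge2s$. For a unit vector $\theta$ let $w=(p-q)\theta$. From $|q\theta+w|=1$ we get $2\ip{q\theta}w=-|w|^2$, hence
\[
 |r\theta|^2=1+\lambda(\lambda-1)|w|^2.
\]
Since $\lambda|w|\le2s$, this lies between $1$ and $1+4s^2$.
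\end{proof}

\subsection{Two analytic support estimates}
A unit vector $\theta\in\R^k$ is a \emph{test direction} of an admissible pair $(q,r)$ if
\[
 |r\theta-q\theta|\ge s,\qquad|r\theta+q\theta|\ge s.
\]
We say that $X$ \emph{passes} this test if
\begin{equation}\label{eq:pass}
\begin{gathered}
 X\cap U(r\theta,\eps s)\ne\emptyset,\qquad X\cap U(-r\theta,\eps s)\ne\emptyset,\\
 X\cap U^\pm(q\theta,Ms)\subset U^\pm(r\theta,\eps s).
\end{gathered}
\end{equation}
A single passed test excludes a whole family of pairs of frames.

\begin{proposition}\label{prop:support}
Let $\theta$ be a test direction of an admissible pair $(q_0,r_0)$, and suppose that $X$ passes it. Let $p,q,r$ be as in Lemma~\ref{lem:extend}, with $\norm{q-q_0}\le\eps s$ and $\norm{r-r_0}\le\eps s$. Then every polytope~\eqref{eq:polytope} satisfies $W_P(p\theta)>W_P(q\theta)$.
\end{proposition}
\begin{proof}
Write
\[
 n=q\theta,\qquad z=\frac{r\theta}{|r\theta|},\qquad
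 Z_+=U(r_0\theta,\eps s),\qquad Z_-=U(-r_0\theta,\eps s).
\]
Then $|n-q_0\theta|\le\eps s$ and $|z-r_0\theta|\le2s^2+\eps s\le2\eps s$.

A point of $Z_+\cup Z_-$ has distance at least $s-\eps s$ from both $q_0\theta$ and $-q_0\theta$, because $\theta$ is a test direction. By~\eqref{eq:pass}, every other point of $X$ has distance more than $Ms$ from both. So all points of $X$ have distance at least $s-2\eps s\ge s/2$ from $n$ and from $-n$. Proposition~\ref{prop:deficit} yields
\begin{equation}\label{eq:narrow}
 W_P(n)\le2-2\cdot\frac a2\cdot\frac{s^2}4+0.02\,as^2=2-0.23\,as^2.
\end{equation}
Next, let $\xi\in X\cap Z_+$ and $\xi'\in X\cap Z_-$. Such points exist by~\eqref{eq:pass}. They are within $3\eps s$ of $z$ and of $-z$, respectively. Hence, for every choice of these points,
\begin{equation}\label{eq:wide}
 \ip z{v(\xi)-v(\xi')}\ge2-18\eps^2s^2-0.02\,as^2=2-0.065\,as^2>W_P(n).
\end{equation}

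\emph{Distant frames.} If $\lambda=1$, then $z=p\theta$, and~\eqref{eq:wide} proves the assertion.

\emph{Nearby frames.} If $\lambda>1$, then $\norm{r-q}=2s$, so $|z-n|\le2s+2s^2\le3s$. Thus $Z_+$ lies within $4s$ of $n$, and $Z_-$ lies within $4s$ of $-n$. Choose $\xi_*\in X$ maximizing $\ip n{v(\cdot)}$. Comparing it with a point $\xi\in X\cap Z_+$, we obtain
\[
 \tfrac a2|n-\xi_*|^2\le D(n,\xi_*)\le D(n,\xi)+0.02\,as^2\le17s^2.
\]
It follows that $|n-\xi_*|\le6s/\sqrt a$, and so $|\xi_*-q_0\theta|\le Ms$. By~\eqref{eq:pass}, $\xi_*\in Z_+\cup Z_-$. Since $\xi_*$ is within distance $1$ of $n$, it is not in $Z_-$. Therefore $\xi_*\in Z_+$. In the same way, a point $\xi_*'\in X$ maximizing $\ip{-n}{v(\cdot)}$ belongs to $Z_-$.

The vector $F=v(\xi_*)-v(\xi_*')$ satisfies $\ip nF=W_P(n)$. By~\eqref{eq:wide} and $|r\theta|\ge1$, it also satisfies
\[
 \ip{r\theta}F\ge\ip zF>W_P(n).
\]
Finally, \eqref{eq:extend} gives $p\theta=(1-\lambda^{-1})n+\lambda^{-1}r\theta$. Hence
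\[
 W_P(p\theta)\ge\ip{p\theta}F
 =(1-\lambda^{-1})\ip nF+\lambda^{-1}\ip{r\theta}F>W_P(n).\qedhere
\]
\end{proof}

\begin{remark}
The margin obtained in the proof is $0.165\,as^2/\lambda$. It tends to zero as $p$ approaches $q$, while the permitted error $\eps s$ in $(q,r)$ stays fixed. For this reason we cover the pairs $(q,r)$ and not the pairs $(q,p)$.
\end{remark}

\subsection{A finite covering of the admissible pairs}
Whether $X$ passes the test $\theta$ of $(q,r)$ depends only on its points in the \emph{test region}
\[
 U^\pm(q\theta,Ms)\cup U^\pm(r\theta,\eps s).
\]

\begin{lemma}\label{lem:tests}
Every admissible pair has at least $\frac15(30Ms)^{1-k}$ test directions whose test regions are pairwise disjoint.
\end{lemma}
\begin{proof}
Let $e,e'$ be unit vectors at which $r-q$ and $r+q$ attain their norms, with signs chosen so that $\ip e{e'}\ge0$. Since they are singular vectors, \eqref{eq:admissible} gives
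\[
 |(r-q)\theta|\ge2s\,|\ip\theta e|,\qquad
 |(r+q)\theta|\ge2s\,|\ip\theta{e'}|.
\]
The vector $\theta_0=(e+e')/|e+e'|$ has scalar product at least $1/\sqrt2$ with each of $e,e'$. So every unit vector within $1/5$ of $\theta_0$ is a test direction.

In the $(k-1)$-dimensional ball of radius $1/6$ in $\theta_0^\perp$, take a maximal set with mutual distances greater than $5Ms$. The balls of radius $5Ms$ about its points cover that ball, so it has at least $(30Ms)^{1-k}$ points. Lift them to the sphere by $x\mapsto x+\sqrt{1-|x|^2}\,\theta_0$. The resulting directions lie within $1/5$ of $\theta_0$, and any two of them satisfy
\[
 |\theta-\theta'|>5Ms,\qquad|\theta+\theta'|\ge8/5>5Ms.
\]
Neither $q$ nor $r$ decreases lengths. The test regions of distinct $\theta,\theta'$ can therefore meet only if one of the four inequalities
\[
 |q\theta\pm r\theta'|\le2Ms,\qquad|r\theta\pm q\theta'|\le2Ms
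\]
holds. For fixed $\theta$, each inequality has at most one solution $\theta'$ in our set, since two solutions would be within $4Ms$ of each other. Each region thus meets at most four others, and a greedy selection retains at least one fifth of the directions.
\end{proof}

Give the $2dk$-dimensional space of pairs of linear maps the norm $\max\{\norm q,\norm r\}$. The admissible pairs lie in its ball of radius $2$. Let $\mathcal N$ be a maximal set of admissible pairs with mutual distances greater than $\eps s$. Every admissible pair is within $\eps s$ of a member of $\mathcal N$, and comparison of volumes gives
\begin{equation}\label{eq:net}
 |\mathcal N|\le\Bigl(1+\frac4{\eps s}\Bigr)^{2dk}\le\Bigl(\frac5{\eps s}\Bigr)^{2dk}.
\end{equation}
For each member of $\mathcal N$, fix test directions as in Lemma~\ref{lem:tests}. These choices do not depend on $X$. We call $X$ \emph{certified} if, for every member of $\mathcal N$, it passes at least one of the fixed tests.

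\begin{proposition}\label{prop:certificate}
If $X$ is certified, then every polytope~\eqref{eq:polytope} has incomparable $k$-shadows.
\end{proposition}
\begin{proof}
Let $p\ne\pm q$. Replacing $p$ by $-p$ does not affect~\eqref{eq:incomparable}, so we may assume $0<\norm{p-q}\le\norm{p+q}$. Lemma~\ref{lem:extend} gives an admissible pair $(q,r)$. It is within $\eps s$ of some $(q_0,r_0)\in\mathcal N$. Apply Proposition~\ref{prop:support} to a test of $(q_0,r_0)$ that $X$ passes.
\end{proof}

\section{Choice of the parameters and probability bounds}\label{sec:parameters}
From now on $X$ consists of $N$ independent points with law $\sigma$. For $n\in S$ and $0<\rho\le2$, the cap $U(n,\rho)$ has measure
\[
 \beta(\rho)=c_d\int_0^\rho\tau^{d-2}(1-\tau^2/4)^{(d-3)/2}\,d\tau,
\]
where $c_d$ is determined by $\beta(2)=1$. Since $d\ge3$, the quotient $\beta(\rho)/\rho^{d-1}$ is nonincreasing. In particular,
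\begin{equation}\label{eq:caps}
 (\rho/2)^{d-1}\le\beta(\rho)\le c_d\,\rho^{d-1}.
\end{equation}

\subsection{The probability of a certificate}
Define $s$ by
\begin{equation}\label{eq:scale}
 N\beta(Ms)=1.
\end{equation}
By~\eqref{eq:caps}, $s$ is comparable to $N^{-1/(d-1)}$, with constants depending on $d$ and $a$. So~\eqref{eq:constants} holds for large $N$.

\begin{proposition}\label{prop:probability}
If $s\le a/1000$, then
\begin{equation}\label{eq:failure}
 \Pr(X\text{ is not certified})\le
 e\sqrt N\Bigl(\frac5{\eps s}\Bigr)^{2dk}
 \exp\Bigl(-\frac1{150}\Bigl(\frac a{280}\Bigr)^{2d-2}(30Ms)^{1-k}\Bigr).
\end{equation}
\end{proposition}
\begin{proof}
We first replace $X$ by a Poisson process $\Pi$ with intensity $N\sigma$. Its numbers of points in disjoint sets are independent Poisson variables, and conditionally on $|\Pi|=N$ it has the law of $X$, see~\cite{LastPenrose}.

Consider one test $\theta$ of an admissible pair $(q,r)$. The sets $U(r\theta,\eps s)$ and $U(-r\theta,\eps s)$ are disjoint. Each contains a cap of radius $\eps s/2$, because $|r\theta|-1\le2s^2\le\eps s/2$. By~\eqref{eq:scale} and the monotonicity of $\beta(\rho)/\rho^{d-1}$, the expected number of points in each is at least
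\[
 \mu=\Bigl(\frac\eps{2M}\Bigr)^{d-1}=\Bigl(\frac a{280}\Bigr)^{d-1}.
\]
Each is therefore occupied with probability at least $1-e^{-\mu}\ge\mu/2$. The set $U^\pm(q\theta,Ms)\setminus U^\pm(r\theta,\eps s)$ is disjoint from both and contains at most two points on average. It is empty of points with probability at least $e^{-2}$. Hence $\Pi$ passes the test with probability at least $e^{-2}\mu^2/4\ge\mu^2/30$.

The tests fixed for one member of $\mathcal N$ have disjoint regions, so their outcomes are independent. By Lemma~\ref{lem:tests}, all of them fail with probability at most
\[
 \exp\Bigl(-\frac{\mu^2}{150}(30Ms)^{1-k}\Bigr).
\]
Sum over $\mathcal N$ using~\eqref{eq:net}. Conditioning on $|\Pi|=N$ costs at most a factor $e\sqrt N$, since $\Pr(|\Pi|=N)=e^{-N}N^N/N!\ge1/(e\sqrt N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except for the lower bound]
Take $a=1$ and $v(\xi)=\xi$, so that $P=P_N$. By Lemma~\ref{lem:shadows} and Proposition~\ref{prop:certificate}, $P_N$ is $k$-Rupert only if $X$ is not certified. For fixed $d$, the factors before the exponential in~\eqref{eq:failure} are bounded by a power of $N$, and $s^{1-k}$ is comparable to $N^{(k-1)/(d-1)}$. Since $k\ge2$, this gives the upper bound in~\eqref{eq:main}.

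For the explicit threshold, let $k=d-1$ and $N\ge10^{18(d-1)}$. By~\eqref{eq:caps} and~\eqref{eq:scale}, $N\le(2/(7s))^{d-1}$, and so $s\le10^{-18}$. Put
\[
 \ell=\log\frac{100}s,\qquad A=\frac1{210\cdot280^4\,s}.
\]
The logarithm of the factors before the exponential is at most
\[
 1+\tfrac12d\ell+2d(d-1)\ell\le2d^2\ell.
\]
We have $2d-2\le4(d-2)$, $A\ge2$ and $2^{d-3}\ge d^2/9$. The exponent therefore has absolute value at least $A^{d-2}/150\ge d^2A/1350$. Thus the right-hand side of~\eqref{eq:failure} is at most
\[
 \exp\bigl(d^2(2\ell-A/1350)\bigr).
\]
At $s=10^{-18}$ we have $2\ell<93$ and $A>7\cdot10^5$, so $2\ell-A/1350<-1$. This expression decreases as $s$ decreases further. The probability of failure is consequently below $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Scale the given body $K_1$ to width $2$. As $a\to0$, the body $K_0$ tends to $K_1$. Fix $a$, take $k=2$, and let $N\to\infty$. By Proposition~\ref{prop:probability}, $X$ is certified with probability tending to one. For each fixed $\rho>0$, also with probability tending to one, every point of $S$ is within $\rho$ of $X$. Then $P=\conv y(X)$ is within Hausdorff distance $\rho^2$ of $K_0$ by~\eqref{eq:deficit}.

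Choose $X$ with both properties. By Proposition~\ref{prop:certificate}, $P$ has incomparable $2$-shadows, and so does every polytope obtained by moving its vertices by at most $as^2/100$. Lemma~\ref{lem:shadows} gives the conclusion for every $k\ge2$.
\end{proof}

\subsection{A matching lower bound}
It remains to exhibit a passage that occurs with the probability stated in~\eqref{eq:main}. Here $C$ denotes constants depending only on $d$, and $N$ is large in terms of $d$.

Put $\delta=N^{-1/(d-1)}$. Define the linear maps
\[
 qe_i=e_i,\qquad pe_i=e_{i+1}\quad(1\le i\le k),\qquad
 \Lambda e_i=8^{i-1}e_i\quad(1\le i\le d),
\]
and let $R(x)=\delta|\Lambda x|$. For unit vectors $x,x'$ and $\theta$,
\begin{equation}\label{eq:radius}
 \delta\le R(x)\le8^d\delta,\qquad
 |R(x)-R(x')|\le8^d\delta\,|x-x'|,\qquad
 R(p\theta)=8R(q\theta).
\end{equation}
Let $S_p,S_q\subset S$ be the images of the unit sphere of $\R^k$ under $p,q$. We shall keep the set
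\[
 V=\bigcup_{n'\in S_p}U(n',R(n'))
\]
free of vertices and place vertices along $S_q$.

For $n\in S_q$ let
\[
 x(n)=\frac{n\pm4R(n)e_1}{|n\pm4R(n)e_1|}\in S_q,
\]
with the sign of the first coordinate of $n$, and with the plus sign if that coordinate vanishes. The denominator lies between $1$ and $1+4R(n)$. Projection onto the unit ball does not increase distances, so for large $N$,
\[
 |x(n)-n|\le4R(n),\qquad|\ip{x(n)}{e_1}|\ge3.5R(n).
\]
We claim that $U(x(n),\delta)$ is disjoint from $V$. Otherwise some $\xi\in U(x(n),\delta)$ lies in $U(n',R(n'))$ with $n'\in S_p$. The first coordinate of $n'$ vanishes, hence
\[
 R(n')\ge|\ip\xi{e_1}|\ge3.5R(n)-\delta\ge2.5R(n).
\]
On the other hand $|n'-n|\le C\delta$, so~\eqref{eq:radius} gives $R(n')\le R(n)+C\delta^2\le2R(n)$. This contradiction proves the claim.

Among the points $x(n)$ choose a maximal set $x_1,\dots,x_m$ with mutual distances greater than $2\delta$. These points lie on the $(k-1)$-dimensional sphere $S_q$, so $m\le C\delta^{1-k}$. The caps $U_j=U(x_j,\delta)$ are disjoint from one another and from $V$. Let $\mathcal E$ be the event that $X$ has exactly one point in each $U_j$ and no point in $V$.

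On $\mathcal E$, every $n\in S_q$ is within $4R(n)+3\delta\le7R(n)$ of $X$. For every unit vector $\theta$ we therefore have
\[
 \dist(q\theta,X)\le7R(q\theta)<R(p\theta)<\dist(p\theta,X).
\]
The support function of $P_N$ at a unit vector $n$ equals $1-\frac12\dist(n,X)^2$. Hence the support function of $p\T P_N$ is strictly smaller than that of $q\T P_N$ in every direction, and $P_N$ is $k$-Rupert.

The set $V$ is covered by $C\delta^{1-k}$ caps of radius $C\delta$. By~\eqref{eq:caps},
\[
 \sigma(V)+m\beta(\delta)\le C\delta^{d-k}\le\tfrac12,\qquad
 N\beta(\delta)\ge2^{1-d},
\]
and $m\le N/2$ because $k<d$. Consequently
\begin{align*}
 \Pr(\mathcal E)
 &=\frac{N!}{(N-m)!}\,\beta(\delta)^m\bigl(1-\sigma(V)-m\beta(\delta)\bigr)^{N-m}\\
 &\ge2^{-dm}\exp\bigl(-2CN\delta^{d-k}\bigr).
\end{align*}
Both $m$ and $N\delta^{d-k}$ are at most a constant times $\delta^{1-k}=N^{(k-1)/(d-1)}$. This proves the lower bound in~\eqref{eq:main} and completes the proof of Theorem~\ref{thm:main}.\qed

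\section{Verification and the scope of the conclusion}
All estimates above can be checked by hand. Once $\mathcal N$ and its tests are fixed, the certificate for a given set $X$ consists of finitely many distance conditions of the form~\eqref{eq:pass}.

The restriction $k\ge2$ is necessary, because no polytope has constant width and so every polytope is $1$-Rupert. Condition~\eqref{eq:rupert} is open in the Hausdorff metric, so Theorem~\ref{thm:dense} cannot extend to any body that is itself Rupert. Centrally symmetric examples follow from ours: since $W_{P-P}=2W_P$, the difference body of a polytope with incomparable shadows has incomparable shadows too.

We have not optimized the constants. In $\R^3$ our examples have far more vertices than the polyhedron of~\cite{SY}, and the argument decides nothing about particular small polyhedra. We also do not know whether the exponential number of vertices in Theorem~\ref{thm:main} can be replaced by a polynomial in $d$.

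The two bounds in~\eqref{eq:main} both come from a constant cost for each patch of size $N^{-1/(d-1)}$ along a great sphere. This suggests that their constants can be made to agree.

\begin{conjecture}
For $d\ge3$ and $2\le k\le d-1$, the limit
\[
 \lim_{N\to\infty}N^{-\frac{k-1}{d-1}}\log\Pr(P_N\text{ is $k$-Rupert})
\]
exists.
\end{conjecture}

\end{document}
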